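\documentclass[12pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{indentfirst}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Tube}{\mathcal{T}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\W}{\mathcal{W}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmq}[thm]{Remark}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title{Specialising Hurwitz covers to full extensions of cyclotomic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Roberts and Venkatesh conjectured that $\Q$ has infinitely many $A_m$- or $S_m$-extensions unramified outside $P$ as soon as $P$ contains the prime divisors of the order of a nonabelian finite simple group. We prove this for every such $P$, without enlarging $P$, after replacing $\Q$ by one cyclotomic field unramified outside $P$.
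\end{abstract}


\section{Introduction}

An extension of number fields of degree $m$ is called \emph{full} if its normal closure has Galois group $A_m$ or $S_m$. This paper deals with full extensions whose ramification is confined to a fixed finite set of primes $P$. We obtain them from a form of Hilbert's irreducibility theorem in which one point serves for infinitely many covers.

Malle and Roberts \cite{MR} asked whether $\Q$ can have infinitely many full extensions unramified outside $P$. Bhargava's mass heuristic \cite{Bha} suggests that it cannot \cite{Rob1}. Call $P$ \emph{anabelian} if it contains the prime divisors of the order of some nonabelian finite simple group; the first example is $\{2,3,5\}$. Roberts and Venkatesh conjectured that the answer is positive for every anabelian $P$ \cite[Conj.~1.1]{RV}. They showed that many Hurwitz covers with bad reduction in $P$ have full geometric monodromy, and Roberts \cite{Rob2} gave extensive numerical evidence.

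The difficulty lies in specialising these covers. Only $P$-integral points can be used, there are finitely many of them on a given base, and Hilbert's theorem says nothing about any particular one. Dvornicich and Zannier \cite{DZ} proved an irreducibility theorem at roots of unity, but there the root of unity, and hence the base field, depends on the cover. We know of no published proof that any number field has infinitely many full extensions unramified outside a finite set.

Our main theorem leads to the following statement.

\begin{thm}
\label{intro_theorem}
Let $P$ be a finite anabelian set of primes, and let $p\in P$ be odd. For every sufficiently large $k$, the field $\Q(\zeta_{p^k})$ has full extensions of arbitrarily large degree which are unramified outside $P$.
\end{thm}

For example, some $\Q(\zeta_{3^k})$ has infinitely many full extensions unramified outside $\{2,3,5\}$. The set $P$ is exactly that of the conjecture, and the base field is itself unramified outside $P$. So the conjecture holds for an open subgroup of the Galois group of the maximal extension of $\Q$ unramified outside $P$ (see Corollary~\ref{product}). We do \emph{not} prove it over $\Q$ itself; Remark~\ref{overQ} says where the method stops. The proof uses the classification of finite simple groups, and we have not made $k$ explicit.

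Here is an outline of the argument. Let $U$ be the affine line with the roots of $t^4+1$ removed, and let $F$ be the $p^k$-th cyclotomic polynomial. Suppose that a cover of $U$ splits over $\ell$-adic discs of controlled radius around the roots of $F$ for all $\ell\neq p$, and satisfies a related condition over a $p$-adic tube $|F|\leq\rho$. If the root discriminant of $\Q(\zeta_{p^k})$ outweighs these radii, we show that the Galois group of the fibre at $\zeta_{p^k}$ has index at most $4\deg F$ in the monodromy group. The degree of the cover plays no role. We then need infinitely many covers with the same radii. The Golod--Shafarevich inequality gives an infinite $2$-tower over $U$ whose $2$-adic radius is of order $k^{-2}$, which is a negligible loss against $p^k$. Over each curve of this tower we form the Hurwitz space of $T$-covers with one branch point, where $T$ is a simple group whose order has all its prime factors in $P$. Its monodromy is full, and the further loss in the radii depends only on $T$ and $P$. A subgroup of bounded index in a large alternating group is the whole group, so the fibres at $\zeta_{p^k}$ are full.

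Section~2 recalls some facts on $p$-adic covers and proves the specialisation result, Theorem~\ref{MainTheorem}. Section~3 constructs the tower and the Hurwitz covers, and deduces Theorem~\ref{intro_theorem}.


\section{Specialisation at roots of unity}

\subsection{Notation and definitions}

Throughout, $p$ is an odd prime and $P$ is a finite set of primes containing $2$ and $p$. Anabelian sets contain $2$ by the Feit--Thompson theorem. We put no condition on ramification at infinite places. Given $k\geq 1$, we write $\zeta$ for a primitive $p^k$-th root of unity, $F\in\Z[t]$ for its minimal polynomial, $K=\Q(\zeta)$ and $n=[K:\Q]$. We let
$$
U=\Spec\Z\left[\frac12,\,t,\,\frac{1}{t^4+1}\right].
$$
Since $\zeta^4+1=(\zeta^8-1)/(\zeta^4-1)$ is a unit, $\zeta$ is a point of $U$ over $\Z[\zeta,1/2]$.

A \emph{cover} is a finite \'etale morphism, unless we mention branch points. A cover $Y\to S$ \emph{splits} over $Z\to S$ if $Y\times_S Z$ is a disjoint union of copies of $Z$. The \emph{monodromy group} of a cover of $U_\Q$ is the image of $\pi_1(U_\Q,\zeta)$ in the group of permutations of the geometric fibre at $\zeta$.

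The absolute value of $\C_\ell$ is normalised by $|\ell|=1/\ell$. We write $D(a,r)$ for the closed disc of centre $a$ and radius $r$, and $\ell$-adic radii are always rational powers of $\ell$. Norms on affinoids are supremum norms.

For $\rho<1$ we define the \emph{tube}
$$
\Tube(\rho)=\{\,|F(t)|\leq\rho\,\},
$$
an affinoid over $\Q_p$. It lies in the residue disc of $t=1$, hence in $U$. The map $F$ makes it finite and flat over a disc, and the fibre $F=0$ is the single point $\Spec\Q_p(\zeta)$. So $\Tube(\rho)$ is connected. A \emph{thickened point} over $\Tube(\rho)$ is an affinoid $Z$, finite and flat over $\Tube(\rho)$, on which $F=0$ is the spectrum of a field. Such a $Z$ is connected for the same reason.

\subsection{Covers of $p$-adic affinoids}
\label{tools}

We use three known results. The first is in \cite[\S3]{DR}; see also \cite[Thm.~2.1]{Lut}.

\begin{thm}[Dwork, Robba]
\label{DR}
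Given a prime $\ell$ and an integer $N$, there is $\rho\in(0,1)$ such that every cover of degree $N$ of the disc $D(0,1)$ over $\C_\ell$ splits over $D(0,\rho)$.
\end{thm}

The second is Hensel's lemma in the following form. Let $\X$ be an affinoid, let $h_1,\dots,h_r\in\mathcal{O}(\X)$, and let $S'$ be a scheme \'etale over $\Spec\mathcal{O}(\X)$. Then a section of $S'$ over $\{h_1=\dots=h_r=0\}$ extends to $\{\max_i|h_i|\leq\varepsilon\}$ for some $\varepsilon>0$.

The third is the relative GAGA theorem \cite{Kop}: if $C$ is a projective curve and $Z$ an affinoid, then analytic spaces finite over $C\times Z$ are the same as schemes finite over $C\times\Spec\mathcal{O}(Z)$.

We also need to move torsors from the locus $F=0$ to a tube. This is a uniform version of an approximation argument of Elkik \cite{Elk}; tubes were used to measure ramification by Abbes and Saito \cite{AS}. Let $T$ be a group of order $N$ and let $c\geq0$ be an integer. A \emph{$c$-order} over a flat $\Z_p$-algebra $\bar A$ is an $\bar A$-algebra $\bar B$ with an action of $T$ such that $\bar B$ is free of rank $N$, its discriminant divides $p^c$, and $\bar B[1/p]$ is a $T$-torsor over $\bar A[1/p]$.

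\begin{lem}
\label{lifts}
There is $\rho\in(0,1)$, depending only on $p$, $T$ and $c$, with the following property. Let $A$ be a $\Z_p$-algebra and let $F\in A$ be such that $\bar A=A/FA$ is flat over $\Z_p$. Let $\X$ be a reduced $\Q_p$-affinoid with a map $A\to\mathcal{O}(\X)$ under which all elements of $A$ have norm at most $1$ and $F$ has norm at most $\rho$. Then to each $c$-order $\bar B$ over $\bar A$ one can attach a nonempty class of $T$-torsors on $\X$, the \emph{lifts} of $\bar B$, such that:
\begin{enumerate}
\item[$(i)$] over $F=0$, each lift is identified with the pull-back of $\bar B[1/p]$;
\item[$(ii)$] any two lifts are isomorphic by an isomorphism which is the identity over $F=0$;
\item[$(iii)$] lifts pull back to lifts under compatible maps of the data $(A,F,\X)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $V$ be the $\Q_p$-scheme of $T$-torsor structures on the free module of rank $N$. It is a closed subscheme of some $\A^s$, the coordinates being the structure constants, the unit element, the matrices of the action, and the inverse of the discriminant. It is smooth, because torsors and bases lift along nilpotent thickenings. It carries a universal $T$-torsor, and $\GL_N$ acts linearly on $\A^s$ by change of basis. Let $h_1,\dots,h_r$ generate the ideal of $V$, and let $\mathcal{B}\subset\A^s$ be the closed polydisc of radius $p^c$.

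Choose a complement $E$ to the tangent bundle of $V$ in the trivial bundle of rank $s$. The addition map $E\to\A^s$ is \'etale along the zero section. By Hensel's lemma there are $\varepsilon>0$ and a map
$$
\pi:\{x\in\mathcal{B} : \max\nolimits_i|h_i(x)|\leq\varepsilon\}\longrightarrow V
$$
which is the identity on $V\cap\mathcal{B}$. The coordinates of $\pi(x)-x$ lie in the ideal of the $h_i$, so $|\pi(x)-x|=O(\max_i|h_i(x)|)$. Now apply Hensel's lemma to the scheme of isomorphisms between the two pull-backs of the universal torsor to $V\times V$. After shrinking $\varepsilon$, we get an isomorphism between them over $\{(x,x')\in(V\cap\mathcal{B})^2 : |x-x'|\leq\varepsilon\}$ which is the identity on the diagonal.

A basis of $\bar B$ defines a point of $V$ with coordinates in $p^{-c}\bar A$. Lift it to a vector $x$ with coordinates in $p^{-c}A$. Then $h_i(x)\in p^{-c'}FA$, where $c'$ depends only on $c$ and the $h_i$. So if $\rho$ is small, $\pi(x)$ is a map $\X\to V\cap\mathcal{B}$ with $|\pi(x)-x|=O(\rho)$. We define the lifts of $\bar B$ to be the pull-backs of the universal torsor by the maps $\pi(x)$. Properties $(i)$ and $(iii)$ are clear.

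Let $x'$ come from a second choice. Lift the change of basis and its inverse to matrices $g,g'$ over $A$. Since $gg'\equiv1\bmod F$, the matrix $g$ is invertible on $\X$ and $|g^{-1}-g'|\leq\rho$. It follows that $g$ acts isometrically and that $|g\cdot x-x'|\leq p^c\rho$. Hence $g\cdot\pi(x)$ and $\pi(x')$ are at distance $O(\rho)$, and they agree over $F=0$. For small $\rho$ this distance is at most $\varepsilon$, which gives $(ii)$.
\end{proof}

\subsection{The main result}

\begin{thm}
\label{MainTheorem}
Let $Y\to U_\Q$ be a cover, and let $\rho_\ell\in(0,1)$ be given for each $\ell\in P$. Assume that:
\begin{enumerate}
\item[$(i)$] $Y$ extends to a cover of $U$ over $\Z[1/P]$;
\item[$(ii)$] for each $\ell\in P\setminus\{p\}$ and each root $a\in\C_\ell$ of $F$, the cover $Y$ splits over $D(a,\rho_\ell)$;
\item[$(iii)$] $Y$ splits over some thickened point over $\Tube(\rho_p)$.
\end{enumerate}
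If
\begin{equation}
\label{MainEq}
p^{k-1}\prod_{\ell\in P}\rho_\ell\geq16,
\end{equation}
then the image of $\Gal(\Qbar/K)$, acting on the fibre at $\zeta$, has index at most $4n$ in the monodromy group of $Y$.
\end{thm}

\begin{proof}
Let $M$ be the monodromy group, $G$ the image of $\Gal(\Qbar/K)$, and $d=[M:G]$. The set $M/G$ corresponds to a connected cover $Y'\to U_\Q$ of degree $d$ with a point $y\in Y'(K)$ above $\zeta$. The cover $Y'$ also satisfies $(i)$, $(ii)$ and $(iii)$.

We first show that $y$ extends to a section of $Y'$ over $\Tube=\Tube(\rho_p)$. Let $Z$ be as in $(iii)$, and let $\Spec L$ be its fibre $F=0$. The $L$-point of $Y'$ given by $y$ extends to a $\Tube$-morphism $Z\to Y'|_\Tube$. This morphism is finite and flat, so its image is a connected component of $Y'|_\Tube$. The fibre of that component over $F=0$ is the image of $\Spec L$, which is the point $y$ with residue field $\Q_p(\zeta)$. So the component has degree one over $\Tube$, as required.

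Choose a basis $f_1,\dots,f_d$ of $\Q(Y')$ over $\Q(t)$ consisting of functions integral over $\Z[t]$. For a large integer $b$, let
$$
\mathcal{S}=\Big\{\sum_{i=1}^{d}\sum_{e=0}^{b-1}a_{ie}\,t^ef_i \;:\; a_{ie}\in\Z,\ 0\leq a_{ie}<2^b\Big\}.
$$
This set has $2^{db^2}$ elements. Let $f$ be a difference of two of them, and suppose that $f$ vanishes to order at least $j$ at $y$. We bound
$$
c=(f/F^j)(y)\in K
$$
at every place $v$ of $K$, using the absolute values that extend the usual ones on $\Q$. At finite places, $|f|\leq1$ wherever $|t|\leq1$, by integrality.

If $v$ lies above $\ell\notin P$, then $Y'$ splits over the residue disc of $\zeta$ by $(i)$. Since $|F'(\zeta)|_v=1$, we get $|c|_v\leq1$. If $v$ lies above $\ell\in P\setminus\{p\}$, we get $|c|_v\leq\rho_\ell^{-j}$ in the same way from $(ii)$.

If $v$ lies above $p$, pull $f/F^j$ back by the section constructed above. The result is an analytic function on $\Tube$. Its maximum is attained where $|F|=\rho_p$, so $|c|_v\leq\rho_p^{-j}$.

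Finally, let $\sigma:K\to\C$ be an embedding, and let $r_\sigma<1$ be the distance from $\sigma\zeta$ to the nearest root of $t^4+1$. The point $\sigma y$ extends to a holomorphic section over the open disc of centre $\sigma\zeta$ and radius $r_\sigma$. On this disc $|t|\leq2$, so $|f|\leq B:=C\,b\,4^b$, where $C\geq1$ is independent of $b$. By Cauchy's inequality,
$$
|\sigma c|\leq B\,\big(r_\sigma\,|F'(\sigma\zeta)|\big)^{-j}.
$$
We have $8r_\sigma\geq|\sigma\zeta^4+1|$, hence $\prod_\sigma r_\sigma\geq8^{-n}$. Moreover $\prod_\sigma|F'(\sigma\zeta)|$ is the absolute discriminant of $K$, which is $p^{n(k-1/(p-1))}\geq p^{n(k-1)}$.

By \eqref{MainEq}, the product of all these bounds, each raised to the local degree, is at most $(2^{-j}B)^n$. Lemma~\ref{box} below shows that $c$ takes at most $(3B)^n$ values, and that $c=0$ if $2^j>B$.

Now sort the elements of $\mathcal{S}$ by their expansions at $y$. Each class modulo $F^j$ breaks into at most $(3B)^n$ classes modulo $F^{j+1}$, and does not break at all once $j>\log_2B$. Distinct elements have distinct expansions, because $Y'$ is connected. Therefore
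$$
db^2\leq n\,(1+\log_2B)\log_2(3B)=4nb^2+O(b\log b).
$$
Letting $b$ tend to infinity gives $d\leq4n$.
\end{proof}

\begin{rmq}
Theorem~\ref{MainTheorem} belongs to the family of arithmetic Lefschetz theorems of Ihara \cite{Iha}, Bost \cite{Bos} and Bost--Charles \cite{BC}. The bound on $d$ is an arithmetic holonomy bound in the sense of Calegari, Dimitrov and Tang \cite{CDT}, and the box argument goes back to Perelli and Zannier \cite{PZ}. Hypothesis $(iii)$ is what lets us profit from the discriminant of $K$ at a prime where $Y$ may have bad reduction.
\end{rmq}

\begin{lem}
\label{box}
Let $B_v>0$ be given for each place $v$ of $K$, with $B_v=1$ for almost all $v$. Write $\prod_vB_v^{n_v}=\beta^n$, where $n_v$ is the local degree. Then at most $(2\beta+1)^n$ elements $c\in K$ satisfy $|c|_v\leq B_v$ for all $v$. If $\beta<1$, only $c=0$ does.
\end{lem}

\begin{proof}
The last statement is the product formula. The conditions at the finite places define a fractional ideal $\mathfrak{a}$. Let $q=\lfloor2\beta\rfloor+1$. If two of the elements $c,c'$ are congruent modulo $q\mathfrak{a}$, then the last statement applies to $(c-c')/q$ with $2\beta/q$ in place of $\beta$, and so $c=c'$. Hence there are at most $q^n$ elements.
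\end{proof}

\begin{cor}
\label{full_fibre}
In the situation of Theorem~\ref{MainTheorem}, suppose that $Y$ has degree $m>4n$ and that its monodromy group contains $A_m$. Then the fibre of $Y$ at $\zeta$ is the spectrum of a full extension of $K$ of degree $m$, unramified outside $P$.
\end{cor}

\begin{proof}
The image of $\Gal(\Qbar/K)$ meets $A_m$ in a subgroup of index less than $m$. As $m>8$, this subgroup is $A_m$. By $(i)$, the fibre extends to a finite \'etale scheme over $\Z[\zeta,1/P]$.
\end{proof}


\section{Applications}

\subsection{A tower of curves}

For a pro-$2$ group $\Pi$, let $\Pi=\Pi_1\supset\Pi_2\supset\cdots$ be the Zassenhaus filtration. Thus $\Pi_i=\Pi\cap(1+I^i)$, where $I$ is the augmentation ideal of $\mathbb{F}_2[[\Pi]]$. The groups $\Pi_i/\Pi_{2i}$ are elementary abelian, and $\Pi_i/\Pi_{i+1}$ is central in $\Pi/\Pi_{i+1}$. We use the following form of the Golod--Shafarevich theorem; see \cite{Ers}.

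\begin{thm}[Golod, Shafarevich, Vinberg]
\label{GS}
Let $\Pi$ be a free pro-$2$ group of rank $r$, and let $w_\lambda\in\Pi_{d_\lambda}$ be a countable family of elements, with $d_\lambda\geq2$. If $1-r\tau+\sum_\lambda\tau^{d_\lambda}<0$ for some $\tau\in(0,1)$, then the quotient of $\Pi$ by the closed normal subgroup generated by the $w_\lambda$ is infinite.
\end{thm}

Hajir, Maire and Ramakrishna \cite{HMR} impose local conditions on towers of number fields by adding deep relations. We use the same device on a geometric fundamental group.

\begin{prop}
\label{tower}
There is a constant $\gamma>0$, depending only on $p$, with the following property. For each $k$ there are a radius $r\geq\gamma k^{-2}$ and a sequence of covers $U_i\to U$ such that:
\begin{enumerate}
\item[$(i)$] $U_i$ is a torsor under a finite \'etale group scheme of $2$-power order over $\Z[1/2]$;
\item[$(ii)$] the generic fibre of $U_i$ is geometrically connected, and its genus tends to infinity with $i$;
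\item[$(iii)$] $U_i$ splits over $D(a,r)$ for each root $a\in\C_2$ of $F$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Pi$ be the maximal pro-$2$ quotient of $\pi_1(U_{\Qbar},0)$. It is free on four generators $x_1,\dots,x_4$. Let $G^+$ and $G$ be the images in $\Aut(\Pi)$ of the absolute Galois groups of $\Q$ and $\Q(\zeta_8)$. By \cite[Exp.~XIII, \S4]{SGA}, the group $\Pi\rtimes G^+$ is a quotient of $\pi_1(U)$. In particular, the action on $\Pi$ is unramified outside $2$.

The group $G$ acts trivially on $\Pi/\Pi_2$, since $\Q(\zeta_8)$ contains the roots of $t^4+1$. Hence $G$ is a pro-$2$ group. The field $\Q(\zeta_8)$ has class number one, and $\Z[\zeta_8,1/2]^\times$ has rank $3$ modulo squares. So $G$ is generated by three elements $\sigma_1,\sigma_2,\sigma_3$.

Let $G_h$ be the group of $\sigma\in G$ acting trivially on $\Pi/\Pi_{h+1}$. Equivalently, $(\sigma-1)I^i\subset I^{i+h}$ for all $i$. Then $G_1=G$, we have $[G_h,G_{h'}]\subset G_{h+h'}$, and squares of elements of $G_h$ lie in $G_{2h}$.

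Put $\tau=3/10$, and give weight $\tau^i$ to a relation taken in $\Pi_i$. By Theorem~\ref{GS}, relations of total weight less than $1/5$ leave an infinite quotient. To \emph{impose} $w\in\Pi_i$ will mean to divide by the closed normal subgroup generated by the orbit $G^+w$. This subgroup is normally generated by at most four translates of $w$, one for each coset of $G$ in $G^+$, together with their images under all words in the three maps $u\mapsto\sigma_j(u)u^{-1}$. Each of these maps sends $\Pi_e$ into $\Pi_{e+1}$. So imposing $w$ costs a weight of at most
$$
4\tau^i\sum_{e\geq0}(3\tau)^e=40\,\tau^i.
$$

\emph{Step 1: making the Galois action finite.} Consider the left-normed commutators of length $h$ in the $\sigma_j$, together with the three elements $\sigma_j^{2^h}$. These are at most $3^h+3$ elements of $G_h$. For each such element $\sigma$, impose the four relations $\sigma(x_j)x_j^{-1}\in\Pi_{h+1}$. The cost is at most $160(3^h+3)\tau^{h+1}$, and we fix $h$ so that this is less than $1/10$. Let $R\subset\Pi$ be the resulting normal subgroup. The group $G$ acts on $\Pi/R$ through a nilpotent group generated by three torsion elements, hence through a finite group. So there is a number field $E$, independent of $k$, whose absolute Galois group acts trivially on $\Pi/R$. Every finite quotient $Q$ of $\Pi/R$ then corresponds to a $Q$-torsor over $U_E$.

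\emph{Step 2: splitting over discs.} Fix an embedding $\Qbar\to\C_2$. Let $L$ be the field generated over $\Q_2$ by $E$ and $\zeta$, so that $[L:\Q_2]\leq n[E:\Q]$. Let $i_0\geq2$ be a power of $2$, to be chosen below, and put
$$
r_{i_0}=\frac{1}{2i_0^2},\qquad r_{i+1}=2^{-1/i^2}r_i\quad(i\geq i_0).
$$
All these radii are at least $r:=1/(8i_0^2)$. We construct $G^+$-stable closed normal subgroups $R=R_{i_0}\subset R_{i_0+1}\subset\cdots$ such that the cover with group $\Pi/R_i\Pi_i$ splits over $D(a,r_i)$ for each root $a\in\C_2$ of $F$.

A double cover of a closed disc which is trivial at the centre $a$ is given by the square root of a unit $g$ with $g(a)=1$, and then $|g-1|<1$. It splits over any subdisc on which $|g-1|<1/4$, in particular after the radius is divided by $4$. Start from $D(a,1/2)\subset U$, and apply this to the quotients of the series $\Pi_1\supset\Pi_2\supset\Pi_4\supset\dots\supset\Pi_{i_0}$. We obtain the required splitting for $i=i_0$.

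Suppose that $R_i$ has been constructed. Let $Q=\Pi/R_i\Pi_{i+1}$, and let $W\subset Q$ be the image of $\Pi_i$, a central elementary abelian subgroup. Let $X$ be the corresponding $Q$-torsor on the disc $D(a,r_i)$ over $L$. The space $X'$ of isomorphisms from the constant torsor with fibre $X_a$ to $X$ is geometrically isomorphic to $X$. It has an $L$-point above $a$, and $W$ acts on it because $W$ is central. By induction $X'/W$ splits over $\C_2$, so the component through the $L$-point is a section defined over $L$. The inverse image of this section is a $W$-torsor over $L$, trivial at $a$, which induces $X$ over $\C_2$.

Each character of $W$ therefore gives a unit
$$
g=1+\sum_{j\geq1}b_j(t-a)^j,\qquad b_j\in\mathfrak{a}_j:=\{b\in L : |b|\,r_i^j<1\}.
$$
On $D(a,r_{i+1})$ the terms with $j\geq2i^2$ have norm less than $1/4$. So the double cover of this smaller disc defined by $g$ depends only on the classes of the $b_j$ in $\mathfrak{a}_j/4\mathfrak{a}_j$ for $j<2i^2$. This leaves at most $2^{4i^2[L:\Q_2]}$ possibilities. Hence the geometric monodromy group $W_a\subset W$ of $X$ over $D(a,r_{i+1})$ has dimension at most $4i^2[L:\Q_2]$. For each of the $n$ roots $a$, lift a basis of $W_a$ to $\Pi_i$ and impose it. This defines $R_{i+1}$, and the cover with group $\Pi/R_{i+1}\Pi_{i+1}$ splits over every $D(a,r_{i+1})$.

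The total cost of Step 2 is at most
$$
160\,n^2\,[E:\Q]\sum_{i\geq i_0}i^2\tau^i.
$$
Since $n<p^k$, this is less than $1/10$ for some $i_0=O(k)$, where the implied constant depends only on $p$. Then $r\geq\gamma k^{-2}$.

\emph{Step 3.} Let $R_\infty$ be the closure of the union of the $R_i$. The group $\Pi/R_\infty$ is infinite by Theorem~\ref{GS}. For $i\geq i_0$ let $\Gamma_i=\Pi/R_\infty\Pi_i$, and let $U_i$ be the cover of $U$ given by the action of $\Pi\rtimes G^+$ on $\Gamma_i$. Then $(i)$ and $(iii)$ hold. All the relations lie in $\Pi_2$, so the generic fibre of $U_i$ is ramified above each of the five points of $\mathbb{P}^1\setminus U$. Its genus $g$ therefore satisfies $2g-2\geq|\Gamma_i|/2$, which proves $(ii)$.
\end{proof}

\subsection{Hurwitz covers}

Let $T$ be a nonabelian finite simple group whose order is invertible in $\Z[1/P]$, and let $\tilde T\to T$ be its universal central extension.

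\begin{lem}
\label{element}
There is an element $\tilde c\in\tilde T$ whose image in $T$ is an involution, such that all generators of $\langle\tilde c\rangle$ are conjugate in $\tilde T$.
\end{lem}

\begin{proof}
Let $u\in T$ be an involution. By Glauberman's $Z^*$-theorem \cite{Gla}, it commutes with a conjugate $u'\neq u$. Choose conjugate lifts $\tilde u,\tilde u'$, and put $\tilde c=\tilde u^{-1}\tilde u'$. Its image $uu'$ is an involution, so $\tilde c^{\,2}$ is central. The squares of $\tilde u$ and $\tilde u'$ are central and equal, which gives $\tilde u\tilde c\,\tilde u^{-1}=\tilde c^{-1}$. Hence $\tilde c^{\,4}=1$, and the only generators of $\langle\tilde c\rangle$ are $\tilde c^{\pm1}$.
\end{proof}

Let $C$ be a smooth projective connected curve over an algebraically closed field of characteristic zero, and let $x\in C$. We write $H(C,x)$ for the set of kernels of the composite maps
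$$
\pi_1(C\setminus\{x\})\longrightarrow\tilde T\longrightarrow T,
$$
where the first arrow is surjective and sends an inertia group at $x$ onto a conjugate of $\langle\tilde c\rangle$. Its elements are Galois covers of $C$ with group $T$, branched only at $x$, with ramification index $2$.

These sets form a family, as in the Kodaira--Parshin construction (compare \cite[\S7]{LV}). Let $C$ be a smooth projective curve with geometrically connected fibres, over $\Z[1/P]$ or over a field of characteristic zero. Let $f$ be the projection to $C$ of the complement of the diagonal in $C\times C$. Since $|T|$ is invertible, the \'etale sheaf $R^1f_*T$ is finite and locally constant, and it commutes with base change \cite[Exp.~XIII, Cor.~2.9]{SGA}. The definition of $H(C,x)$ is purely algebraic, and over $\C$ it is invariant under isotopy. So there is an open and closed subscheme
$$
H\subset(R^1f_*T)/\Aut(T)
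$$
whose geometric fibres in characteristic zero are the sets $H(C,x)$. Thus $H\to C$ is a cover, and automorphisms of $C$ lift canonically to $H$. We shall use the following consequence of the construction.
\begin{enumerate}
\item[$(*)$] Let $Z\to C$ be a morphism with $Z$ connected. A $T$-torsor on the complement of its graph in $C\times Z$, one of whose geometric fibres belongs to $H$, defines a lift $Z\to H$.
\end{enumerate}

The first part of the next proof follows Dunfield and Thurston \cite[Thm.~7.4]{DT}; see also \cite{RV}.

\begin{lem}
\label{monodromy}
The degree $m$ of $H\to C$ tends to infinity with the genus $g$ of $C$. If $g$ is large enough, the geometric monodromy group of $H\to C$ contains $A_m$.
\end{lem}

\begin{proof}
We work over $\C$. The topological fundamental group $\pi$ of $C\setminus\{x\}$ is free on $a_1,b_1,\dots,a_g,b_g$, and $\delta=\prod_i[a_i,b_i]$ is a loop around $x$. By Lemma~\ref{element}, the elements of $H(C,x)$ come from the surjections $\pi\to\tilde T$ with $\delta\mapsto\tilde c$. Since $\tilde T$ is perfect, there is $g_0$ such that every element of $\tilde T$ is a product of $g_0$ commutators whose entries generate $\tilde T$. So the images of the $a_i,b_i$ with $i\leq g-g_0$ can be prescribed arbitrarily, and $m\geq|T|^{2(g-g_0)}/|\Aut(T)|$.

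We use the main theorem of Catanese, L\"onne and Perroni \cite[\S3]{CLP} in the following special case. Let $G$ be a finite group with $H_2(G,\Z)=0$. If $g$ is large, then any two surjections $\pi\to G$ which send $\delta$ to the same nontrivial element are equivalent under $\Aut(G)$ and the mapping class group of $(C,x)$. (Their complete invariant $\varepsilon$ takes the same value on both, since the two values differ by an element of a quotient of $H_2(G,\Z)$.)

Take $G=\tilde T^6$, which has trivial Schur multiplier. Six distinct elements of $H(C,x)$ give a map $\pi\to G$ with $\delta\mapsto(\tilde c,\dots,\tilde c)$. Its image surjects onto $T^6$, because $T$ is simple and nonabelian. It is therefore all of $G$, because $G$ is a perfect central extension of $T^6$. Automorphisms of $G$ permute the kernels of the six projections to $T$. So the mapping class group is transitive on the six-element subsets of $H(C,x)$. For $m\geq12$ it is then $6$-transitive, by the theorem of Livingstone and Wagner, and so its image contains $A_m$ by the classification of finite simple groups \cite[\S7.3, \S9.4]{DM}.

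The monodromy of $H\to C$ is the action of the point-pushing subgroup, which is normal in the mapping class group \cite[\S4.2]{FM}. It therefore suffices to show that this subgroup acts nontrivially. Choose an element of $H(C,x)$ on which the simple closed curve $b_1$ has trivial monodromy. Let $b_1'$ be the parallel curve passing on the other side of $x$. Its monodromy is an involution. The two curves are isotopic in $C$, so a point-push carries one to the other, and this point-push moves the chosen element.
\end{proof}

In the next two lemmas the essential point is that the radii do not depend on the curve.

\begin{lem}
\label{discs}
For each prime $\ell$ there is $\eta_\ell\in(0,1)$, depending only on $\ell$ and $T$, with the following property. If $C$ is a curve over $\C_\ell$ as above, and $D(0,1)\subset C$ is an affinoid subdomain isomorphic to a disc, then $H$ splits over $D(0,\eta_\ell)$.
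\end{lem}

\begin{proof}
Let $z$ be the coordinate of the disc, and let $X\to C$ be a $T$-cover representing an element of $H(C,0)$. Its normalised pull-back under $z=w^2$ is \'etale over $|w|\leq1$. By Theorem~\ref{DR} it splits over $|w|\leq\rho$, where $\rho$ depends only on $\ell$ and $|T|$. So over $|z|\leq\rho^2$ the cover $X$ is induced from the double cover $w^2=z$ by a homomorphism $\Z/2\to T$.

Choose $\eta_\ell\leq\rho^2/8$, and let $u$ be the coordinate on $Z=D(0,\eta_\ell)$. Over $\{|z|\leq\rho^2\}\times Z$ take the branched $T$-cover induced from $w^2=z-u$. Over $(C\setminus\{|z|<\rho^2\})\times Z$ take the constant family $X$. On the overlap we have $|u/z|<|4|$, so $1-u/z$ has an analytic square root equal to $1$ at $u=0$. This square root glues the two families. By GAGA and $(*)$ we get a section of $H$ over $Z$ through the given point. As that point was arbitrary, $H$ splits over $Z$.
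\end{proof}

\begin{lem}
\label{tubes}
There is $\rho_p\in(0,1)$, depending only on $p$ and $T$, with the following property. Let $C$ be a curve over $\Z[1/P]$ as above, with a finite map $t:C\to\mathbb{P}^1$ which is \'etale over $U$. Then, for every $k$, there are a thickened point $Z$ over $\Tube(\rho_p)$ and a lift $Z\to C$ over which $H$ splits.
\end{lem}

\begin{proof}
Choose a point $\bar x$ of $C$ modulo $p$ with $t(\bar x)=1$. Let $O$ be the ring of integers of a finite unramified extension of $\Q_p$ over whose residue field $\bar x$ is rational. We work over $O$. The function $t$ maps the residue disc of $\bar x$ isomorphically onto that of $1$, so every tube lifts to $C$. Let $x$ be the resulting point above $\zeta$. Choose a finite extension $L$ of $O[\zeta,1/p]$ over which each element of $H(C,x)$ is represented by a branched $T$-cover.

The ring $O[\zeta]$ is a discrete valuation ring with finite residue field, so $\mathcal{O}_L$ is generated over it by one element. Lift the minimal polynomial of this element to a monic $g\in O[t][u]$, and put $R=O[t,u]/(g)$. Then $R$ is finite and flat over $\Z_p[t]$, it is generically \'etale, and $R/FR=\mathcal{O}_L$. Let $Z$ be the pull-back of $\Spec R$ to $\Tube(\rho_p)$, where $\rho_p$ will be chosen shortly. This is a reduced thickened point with a lift $Z\to C$. By GAGA and $(*)$, it suffices to extend each of our covers $X\to C_L$ to a finite analytic $T$-cover of $C\times Z$ which is a torsor away from the graph of $Z$.

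Cover the special fibre of $C$ by finitely many affine opens $\Spec A_i\subset C$, with associated affinoids $\W_i\subset C$. We arrange that only $\Spec A_0$ contains $\bar x$, that it lies above $U$, and that $\bar x$ is the only zero of $t-1$ on its special fibre. Write $t_1$ and $t_2$ for the function $t$ on $C$ and on $Z$. The graph of $Z$ is the locus $t_1=t_2$ in $\W_0\times Z$. For $i\neq0$, let $\X_i=\W_i\times Z$, and let $A_i'$ be the $p$-adic completion of $A_i\otimes_OR$. For $i=0$, do the same and then adjoin $w=\sqrt{t_1-t_2}$ to both.

Each ring $\bar A_i=A_i'/FA_i'$ is the completion of a smooth $\mathcal{O}_L$-algebra; for $i=0$ this uses that $p$ is odd and $t$ is \'etale. Let $\bar B_i$ be its normalisation in the pull-back of $X$. Then $\bar B_i[1/p]$ is a $T$-torsor, also for $i=0$, because the ramification index at $x$ is $2$. Being normal and finite over a regular ring of dimension two, $\bar B_i$ is locally free. After refining the covering we may assume that it is free.

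We claim that the discriminant of $\bar B_i$ divides $p^c$, with $c$ depending only on $p$ and $N=|T|$. It suffices to check this at the generic points of the special fibre. After completion, we have a Galois extension of discretely valued fields of degree dividing $N$, and the base field contains $\mu_p$. Such an extension is a tower made of an unramified extension, a tame Kummer extension, and Kummer extensions of degree $p$. Each Kummer step is generated by a root of a binomial $y^e-\alpha$ with $e\leq N$ and $\alpha$ dividing $p^N$. The claim follows. So the $\bar B_i$ are $c$-orders, and we let $\rho_p$ be the radius given by Lemma~\ref{lifts} for this $c$.

Choose a lift of $\bar B_i$ on each $\X_i$. For $i\neq j$, the fibre product of $\X_i$ and $\X_j$ over $C\times Z$ carries two lifts of the same order, since normalisation commutes with \'etale base change. By Lemma~\ref{lifts}, the gluing isomorphism given by $X$ over $F=0$ extends to an isomorphism between them. In the same way, the action of $w\mapsto-w$ on $\bar B_0$ extends to the lift on $\X_0$.

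The affinoid $Z$ is connected, and the nonempty intersections of the $\W_i$ are geometrically connected. So every connected component of the $\X_i$ and of their fibre products meets $F=0$. An isomorphism of torsors on one of these spaces is therefore determined by its restriction to $F=0$. Consequently the extended action of $w\mapsto-w$ is an involution, and the extended gluing isomorphisms are compatible with it and with each other. Take the quotient by this involution over $\W_0\times Z$, and glue it to the other lifts. This is the required extension of $X$.
\end{proof}

\subsection{Full extensions}

\begin{proof}[Proof of Theorem~\ref{intro_theorem}]
Let $T$ be a nonabelian finite simple group whose order is invertible in $\Z[1/P]$. Fix $k$, and let $r$ and $U_i$ be as in Proposition~\ref{tower}. By Abhyankar's lemma, the normalisation $C_i$ of $\mathbb{P}^1_{\Z[1/P]}$ in $U_i$ is a smooth projective curve over $\Z[1/P]$. Let $H_i\to C_i$ be its Hurwitz cover.

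The group scheme acting on $U_i$ acts on $C_i$, hence on $H_i$. So the restriction of $H_i$ to $U_i$ descends to a cover $Y_i$ of $U$ over $\Z[1/P]$, with
$$
Y_i\times_UU_i\simeq H_i|_{U_i}.
$$
By Lemma~\ref{monodromy}, the degree $m_i$ of $Y_i$ tends to infinity, and for large $i$ its monodromy group contains $A_{m_i}$.

We check the hypotheses of Theorem~\ref{MainTheorem}, with radii independent of $i$. Condition $(i)$ holds by construction. Let $\ell\in P\setminus\{p\}$, and let $a\in\C_\ell$ be a root of $F$. If $\ell$ is odd, then $U_i$ splits over the residue disc of $a$, and Lemma~\ref{discs} shows that $Y_i$ splits over $D(a,\rho_\ell)$ with $\rho_\ell=\eta_\ell/\ell$. If $\ell=2$, then $U_i$ splits over $D(a,r)$, and the same lemma allows us to take $\rho_2=\eta_2r\geq\eta_2\gamma k^{-2}$. This is $(ii)$. Lemma~\ref{tubes} gives $(iii)$.

The left-hand side of \eqref{MainEq} is at least $\gamma'p^kk^{-2}$, where $\gamma'>0$ depends only on $P$, $p$ and $T$. So \eqref{MainEq} holds when $k$ is large. For such $k$, Corollary~\ref{full_fibre} applies to $Y_i$ for all large $i$, and gives full extensions of $K$ of degree $m_i$ unramified outside $P$.
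\end{proof}

\begin{cor}
\label{product}
Let $P$ be a finite anabelian set, and let $\Q_P$ be the maximal extension of $\Q$ unramified outside $P$. Then an open normal subgroup of $\Gal(\Q_P/\Q)$ surjects onto the product of infinitely many distinct alternating groups.
\end{cor}

\begin{proof}
Let $K$ be as in Theorem~\ref{intro_theorem}, and let $K'$ be the compositum of its finitely many quadratic extensions inside $\Q_P$. The field $K'$ is Galois over $\Q$. The normal closure of a full extension of $K$ of degree $m\geq5$ inside $\Q_P$ generates an $A_m$-extension of $K'$. Galois extensions with distinct nonabelian simple groups are linearly disjoint, and the result follows.
\end{proof}

\begin{rmq}
\label{overQ}
The covers $Y_i$ are defined over $\Q$, but the point at which we specialise them is not. The factor $p^{k-1}$ in \eqref{MainEq} comes from the discriminant of $K$, and it is the only term that offsets the radii $\rho_\ell$. At a rational point there is no such factor. This is why the argument does not reach the conjecture of Roberts and Venkatesh over $\Q$.
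\end{rmq}


\end{document}
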